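# Efficiency of the Kiefer–Wolfowitz Estimator in Semiparametric Mixture Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kiefer and Wolfowitz proved in 1956 that maximum likelihood is consistent in mixture models with a Euclidean parameter and an unknown mixing distribution. Asymptotic normality and efficiency of the Euclidean component have been known only for special models. We answer this question for bounded analytic kernels with a latent variable in a compact interval. In general the answer is negative: the error is $o_P(\sqrt{\log n/n})$, and this rate cannot be improved. However, if the mixing distribution has a density bounded away from zero, the estimator is efficient outside a set of sample sizes of logarithmic density zero. No exceptional set is needed for the Heckman–Singer estimator with piecewise constant baseline hazard, or for random-intercept logistic regression with regular covariates. The proofs have parallels with a sensitivity analysis developed for entropic optimal transport. They also give chi-square limits for the profile likelihood ratio.

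***Keywords:*** Nonparametric maximum likelihood, semiparametric efficiency, mixed proportional hazards, profile likelihood, entropic optimal transport

***MSC 2020 subject classification:*** Primary 62G20, 62F12; Secondary 62N02, 90C31

## 1 Introduction

Neyman and Scott (1948) showed that maximum likelihood can fail when each observation carries its own nuisance parameter. Kiefer and Wolfowitz (1956) treated these parameters as draws from an unknown distribution, maximized the likelihood over that distribution as well, and proved consistency. Their estimator has become a standard tool for unobserved heterogeneity, for instance in duration analysis (Heckman and Singer, 1984) and in logistic regression (Follmann and Lambert, 1989).

Let $k_{\theta,z}$ be probability densities indexed by $\theta$ in a compact set $\Theta\subset\mathbb R^d$ and $z$ in a compact interval $Z$. For a probability measure $G$ on $Z$ put
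$$f_{\theta,G}=\int k_{\theta,z}\,dG(z),\qquad \ell_n(\theta,G)=\sum_{i=1}^n\log f_{\theta,G}(X_i),\qquad pl_n(\theta)=\max_G\ell_n(\theta,G).$$
The observations are i.i.d. with law $P$ and density $f_{\theta_0,G_0}$. A *Kiefer–Wolfowitz estimator* is any maximizer $(\hat\theta_n,\hat G_n)$ of $\ell_n$. Inference requires its limit distribution. With $\tilde I$ the efficient information, the question is whether
$$\sqrt n(\hat\theta_n-\theta_0)\xrightarrow{\ \mathcal D\ }\mathcal N(0,\tilde I^{-1}).\tag{1.1}$$

Van der Vaart (1996) proved (1.1) for three models, and Murphy and van der Vaart (2001) treated case-control studies. Their method, described in general form by Murphy and van der Vaart (2000), requires an approximately least favorable submodel through the estimator, which must be constructed for each model. For mixtures without a Euclidean parameter, van de Geer (1997) obtained efficiency of linear functionals under conditions on least favorable directions, and Lambert and Tierney (1984) studied Poisson mixtures. To our knowledge, (1.1) has remained open for general smooth kernels, and in particular for the Heckman–Singer estimator (see Hausman and Woutersen, 2014).

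Table 1 summarizes our answer. All entries assume a bounded analytic kernel, identifiability, an infinitely supported $G_0$ and an invertible $\tilde I$.

**Table 1:** Behavior of the Kiefer–Wolfowitz estimator.

| Additional condition | Conclusion | Theorem |
|---|---|---|
| None | Error $o_P(\sqrt{\log n/n})$, which is sharp | 3.1, 3.3 |
| Polynomial lower mass bound for $G_0$ | (1.1) outside a set of $n$ of logarithmic density zero | 3.2 |
| Censored mixed proportional hazards, $G_0$ not singular | (1.1) | 4.1 |
| Random-intercept logit, regular covariates and $G_0$ | (1.1) | 4.2 |

Our method has parallels with the analysis of entropic optimal transport by Hundrieser, Klatt and Munk (2024). They derive bounds on the optimizers from the optimality equations and control the empirical process on the function classes that these bounds dictate. Their linearized operator can be inverted only on a small domain. They therefore avoid the implicit function theorem, treat finitely many directions exactly, and bound the rest uniformly.

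The two settings are related because $-pl_n(\theta)/n$ is the entropic transport value for the cost $-\log k_{\theta,z}(x)$, with the empirical measure as first marginal and a free second marginal (Rigollet and Weed, 2018). Our linearized operator is also invertible only on a small domain. One difference is that the uniform bound on the remaining directions can fail. We let the truncation depend on $n$ and split the directions into three groups. The estimator fits the data almost exactly in the first group and can hardly move in the third. The bias comes from the *window* between them, and we bound it in terms of the dimension of that window.

Section 2 collects assumptions and basic bounds. Section 3 contains the main results, Section 4 the two applications, and Section 5 the sensitivity analysis. Section 6 discusses limitations. Proofs not given in Section 3 are in the appendix.

**Notation.** The empirical measure is $\mathbb P_n$, and $\mathbb G_n=\sqrt n(\mathbb P_n-P)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(P)$, and $\Pi_L$ for the orthogonal projection onto $L$. These act componentwise on vectors. Constants $c,C>0$ depend only on the model and may change from line to line. Probabilities are outer probabilities where necessary.

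## 2 Preliminaries on Semiparametric Mixtures

Dividing all densities by $f_{\theta_0,G_0}$ does not change the estimator. We therefore take $k_{\theta,z}$ to be a density with respect to $P$, so that $f_{\theta_0,G_0}=1$. Write $k_z=k_{\theta_0,z}$ and $\dot k_z=\nabla_\theta k_{\theta,z}|_{\theta=\theta_0}$. The score for $\theta$ and the score operator for $G$ are
$$s_0=\int\dot k_z\,dG_0(z),\qquad Ah=\int k_z\,h(z)\,dG_0(z).$$
Let $\mathcal T$ be the closure of $\{Ah:h\text{ bounded}\}$ in $L^2(P)$. The efficient score is $\tilde s=s_0-\Pi_{\mathcal T}s_0$, and $\tilde I=P\tilde s\tilde s^\top$. The general results assume the following.

**(A1)** The maps $(\theta,z)\mapsto k_{\theta,z}(x)$ extend holomorphically to a common complex neighborhood of $\Theta\times Z$, where they are bounded uniformly in $x$. On $\Theta\times Z$ they are uniformly bounded away from zero.

**(A2)** The point $\theta_0$ is interior to $\Theta$, the support of $G_0$ is infinite, and $\tilde I$ is invertible. Moreover, $f_{\theta,G}=1$ almost surely only if $(\theta,G)=(\theta_0,G_0)$.

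Call a uniformly bounded function class *tame* if its metric entropy in the supremum norm is $O(\log^2(1/\epsilon))$. Applying a Lipschitz function to members of finitely many tame classes gives a tame class. Let $T_j$ be the Chebyshev polynomials of $Z$, normalized to have supremum norm one.

**Lemma 2.1** (Structure and optimality).

1. There is $\rho<1$ such that $k_z=\sum_ja_jT_j(z)$ and $\dot k_z=\sum_j\dot a_jT_j(z)$, with $\|a_j\|_\infty+\|\dot a_j\|_\infty\le C\rho^j$.
2. The classes $\{f_{\theta,G}\}$ and $\{\nabla_\theta f_{\theta,G}\}$ are tame.
3. All $k_z$ and all $a_j$ belong to $\mathcal T$.
4. If $G$ maximizes $\ell_n(\theta,\cdot)$, then $\mathbb P_n(k_{\theta,z}/f_{\theta,G})\le1$ for all $z\in Z$.

Part 4 is the gradient inequality of Lindsay (1983). In transport terms, the two entropic potentials are $-\log f_{\theta,G}$ and $z\mapsto-\log\mathbb P_n(k_{\theta,z}/f_{\theta,G})$. The first ranges over a tame class and the second is nonnegative.

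**Lemma 2.2** (Empirical process on tame classes). Let $\mathcal F$ be tame, let $B=B_n$ be deterministic sets, and let $N=N_n\to\infty$ satisfy $N\ge nP(B)$. With probability tending to one, every $g\in\mathcal F$ satisfies
$$\sqrt n\,|\mathbb G_n(g1_B)|\le C\big(\sqrt n\,\|g1_B\|\log N+\|g1_B\|_\infty\log^2N+N^{-1}\big).$$

## 3 Main Results

We call the estimator *efficient* along a sequence of sample sizes if, along that sequence,
$$\sqrt n(\hat\theta_n-\theta_0)=\tilde I^{-1}\mathbb G_n\tilde s+o_P(1)\qquad\text{and}\qquad 2\big(pl_n(\hat\theta_n)-pl_n(\theta_0)\big)\xrightarrow{\ \mathcal D\ }\chi^2_d.$$
The first relation implies (1.1). Each positive result follows by constructing a window (Definition 5.1) and applying Corollary 5.3.

### 3.1 A General Expansion

Define
$$\omega(r)=\sup_{z\in Z}\ \inf_{\|h\|_\infty\le r}\|\Pi_{\mathcal T}\dot k_z-Ah\|.$$
The components of $\Pi_{\mathcal T}\dot k_z$ range over a compact subset of $\mathcal T$, so $\omega(r)\to0$ as $r\to\infty$.

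**Theorem 3.1** (Expansion and rate). Under (A1) and (A2),
$$\sqrt n(\hat\theta_n-\theta_0)=\tilde I^{-1}\mathbb G_n\tilde s+O_P\big(\omega(n^{1/4})\sqrt{\log n}\big)+o_P(1).$$
In particular, $\hat\theta_n-\theta_0=o_P(\sqrt{\log n/n})$. If $\omega(r)=o((\log r)^{-1/2})$, the estimator is efficient along all $n$.

*Proof.* Take a grid in $Z$ of mesh $1/\log n$. At each grid point choose $h$ with $\|h\|_\infty\le n^{1/4}$ and approximation error at most $\omega(n^{1/4})+1/n$. Let $g_1,\dots,g_N$, with $N\le C\log n$, be the components of the resulting functions $Ah$.

Let $L_n$ be spanned by the left singular vectors of the map $t\mapsto\sum_it_ig_i$ whose singular values are at least $n^{-1/8}$. Every unit vector of $L_n$ equals $Ah$ for some $\|h\|_\infty\le\sqrt N\,n^{3/8}$, and every $g_i$ is within $n^{-1/8}$ of $L_n$. Put $M_n=L_n+\operatorname{span}\{a_j:j\le C\log n\}$ with $C$ large. Since $z\mapsto\dot k_z$ is Lipschitz,
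$$\sup_z\|(\Pi_{\mathcal T}-\Pi_{L_n})\dot k_z\|\le\omega(n^{1/4})+C/\log n.$$
Thus $(L_n,M_n)$ is a window with $\varepsilon_n\le C\omega(n^{1/4})\sqrt{\log n}+o(1)$. ∎

### 3.2 Efficiency for Almost All Sample Sizes

The next result needs no information about the least favorable direction.

**Theorem 3.2** (Almost all sample sizes). Assume (A1), (A2), and that $G_0(I)\ge c|I|^\kappa$ for some $\kappa$ and all intervals $I\subset Z$. There is a deterministic set $E\subset\mathbb N$ with
$$\frac1{\log N}\sum_{n\in E,\ n\le N}\frac1n\longrightarrow0$$
such that the estimator is efficient along $\mathbb N\setminus E$.

*Proof. Step 1 – A spectral window.* Regard $A$ as an operator on $L^2(G_0)$, with singular system $A\varphi_i=\sigma_ie_i$ and $\sigma_1\ge\sigma_2\ge\dots>0$. The $e_i$ form a basis of $\mathcal T$, and Lemma 2.1 gives $\sigma_i\le C\rho^i$. The adjoint is $A^*g(z)=\langle k_z,g\rangle$.

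This function is uniformly within $n^{-2}\|g\|$ of a polynomial $p$ of degree $J\le C\log n$. Markov's inequality $\|p'\|_\infty\le CJ^2\|p\|_\infty$ shows that $|p|\ge\|p\|_\infty/2$ on an interval of length $c/J^2$. Hence
$$\|A^*g\|_\infty\le C(\log n)^\kappa\big(\|A^*g\|_{L^2(G_0)}+n^{-2}\|g\|\big).\tag{3.1}$$
With $b=\kappa+5$, set
$$L_n=\operatorname{span}\{e_i:\sqrt n\,\sigma_i\ge\log^bn\},\qquad M_n=\operatorname{span}\{e_i:\sqrt n\,\sigma_i\ge\log^{-b}n\}.$$
Then $\dim M_n\le C\log n$. Applying (3.1) to unit vectors $g\perp M_n$ gives (W2).

A unit vector $\sum t_ie_i\in L_n$ equals $Ah$ for $h=A^*g$ and $g=\sum t_i\sigma_i^{-2}e_i$. Here $\|g\|\le n$ and $\|h\|_{L^2(G_0)}\le\sqrt n\log^{-b}n$, so (3.1) gives (W1). Finally, $\Pi_{L_n}\to\Pi_{\mathcal T}$ strongly, and therefore uniformly on compact sets. This gives (W3).

*Step 2 – Averaging over $n$.* The numbers $m_i=\sum_j\rho^{-j}|\langle\dot a_j,e_i\rangle|^2$ are summable. By Cauchy–Schwarz, $\beta_n^2\le C\sum_{i:\,e_i\in W_n}m_i$.

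If $e_i\in W_n$, then $|\log n+2\log\sigma_i|\le2b\log\log n$. For each $i$, the sum of $1/n$ over such $n\le N$ is therefore at most $C\log\log N$. Summing over $3\le n\le N$, we obtain
$$\sum_n\frac{\beta_n^2}n\le C\log\log N,\qquad\sum_n\frac{\dim W_n}n\le C\log N\log\log N.$$
Cauchy–Schwarz now yields $\sum_n\varepsilon_n/n\le C(\log N)^{1/2}(\log\log N)^{3/2}$. Take $E=\{n:\varepsilon_n>(\log n)^{-1/4}\}$. ∎

### 3.3 Sharpness

**Theorem 3.3** (Failure of the parametric rate). Let $\zeta_n>0$ tend to zero. There are a model on a countable sample space satisfying (A1) and (A2), with $d=1$ and $G_0$ uniform, and sample sizes $n_l\to\infty$ such that
$$\frac{|\hat\theta_{n_l}-\theta_0|}{\zeta_{n_l}\sqrt{\log n_l/n_l}}\longrightarrow\infty\quad\text{in probability.}$$

Thus (1.1) is false in general, the rate in Theorem 3.1 is optimal, and the exceptional set in Theorem 3.2 cannot be removed. The failure belongs to the estimator: in this model a simple sample mean is $\sqrt n$-consistent.

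## 4 Examples

In both examples $Z\subset(0,\infty)$, and the latent variable is independent of the covariates.

### 4.1 The Heckman–Singer Estimator

Let $V$ be a covariate and $\bar Y\in(0,t^*]$ a censoring time, jointly independent of the frailty $z$. Given these variables, a duration has hazard
$$z\exp(\theta^\top b(t,V)).$$
Assume that the supremum and total variation of $b(\cdot,V)$ on $[0,t^*]$ are bounded uniformly in $V$. We observe $V$, the censored duration $Y$, and the indicator $\delta$ of an uncensored observation. Condition (A1) holds.

**Theorem 4.1** (Mixed proportional hazards). Suppose that $G_0$ has a nonzero absolutely continuous part.

1. Under (A2), the estimator is efficient along all $n$.
2. Partition $[0,t^*]$ into consecutive nondegenerate intervals $I_1,\dots,I_K$, and let $b(t,V)=(V,1_{I_2}(t),\dots,1_{I_K}(t))$. Then (A2) holds if $\theta_0$ is interior, $\operatorname{Cov}(V)$ is invertible, the true coefficient $\gamma_0$ of $V$ is nonzero, and $P(\bar Y=t^*\mid V)>0$ almost surely.

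The covariates may be discrete, and the support of $G_0$ may be smaller than $Z$. The information matrix of this model was studied by Hahn (1994) and by Ridder and Woutersen (2003).

### 4.2 Logistic Regression with a Random Intercept

Let $V_1,\dots,V_K$ be bounded covariates, with $K\ge2$. Given these and $z$, the responses $Y_t\in\{0,1\}$ are independent with odds $z\exp(\theta^\top V_t)$. Condition (A1) again holds. Put $q_t=\exp(-\theta_0^\top V_t)$.

**Theorem 4.2** (Random-intercept logit). Suppose that $\theta_0$ is interior, $\mathbb E(V_1-V_2)(V_1-V_2)^\top$ is invertible, $q_1$ has infinite support, and $G_0$ has a density bounded away from zero on $Z$.

1. The estimator is efficient outside a set of sample sizes of logarithmic density zero.
2. Suppose in addition that $q=(q_1,\dots,q_K)$ is supported on a cube $I^K$, has a positive Lipschitz density there, and that $\mathbb E[V\mid q]$ is Lipschitz. Then the estimator is efficient along all $n$.

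Part 2 applies, for example, when $\theta_0\ne0$ and the covariates are scalar with a positive Lipschitz joint density on a cube $[a,a']^K$.

## 5 Sensitivity Analysis

**Definition 5.1.** A *window* is a sequence of deterministic subspaces $L_n\subset M_n\subset\mathcal T$, with $\dim M_n\le C\log n$, that satisfies the following for large $n$.

- **(W1)** For every unit vector $g\in L_n$ there is $h$ with $n^{-1/2}\|h\|_\infty+\|g-Ah\|\le\log^{-4}n$.
- **(W2)** $\sup_z\|k_z-\Pi_{M_n}k_z\|\le n^{-1/2}\log^{-4}n$.
- **(W3)** $\sup_z\|(\Pi_{\mathcal T}-\Pi_{L_n})\dot k_z\|\to0$.

Let $W_n$ be the orthogonal complement of $L_n$ in $M_n$, and put
$$\beta_n=\sup_z\|\Pi_{W_n}\dot k_z\|,\qquad D_n=\sqrt{\dim W_n}+\log\log n,\qquad\varepsilon_n=\beta_nD_n.$$
Condition (W3) implies $\beta_n\to0$.

**Theorem 5.2** (Expansion of the profile score). Assume (A1) and (A2), and fix a window. Let $(\tilde\theta_n,\tilde G_n)$ be random, with $\tilde G_n$ maximizing $\ell_n(\tilde\theta_n,\cdot)$. Suppose that $\ell_n(\tilde\theta_n,\tilde G_n)\ge-\log n$ with probability tending to one. Then $\tilde\theta_n\to\theta_0$ in probability and, with $\tau=\sqrt n(\tilde\theta_n-\theta_0)$,
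$$n^{-1/2}\nabla_\theta\ell_n(\tilde\theta_n,\tilde G_n)=\mathbb G_n\tilde s-\tilde I\tau+o_P(1+|\tau|)+O_P(\varepsilon_n).$$

**Corollary 5.3.** For every window,
$$\sqrt n(\hat\theta_n-\theta_0)=\tilde I^{-1}\mathbb G_n\tilde s+O_P(\varepsilon_n)+o_P(1).$$
The estimator is efficient along every sequence of sample sizes on which $\varepsilon_n\to0$.

**Remark 5.4** (On the proof). The gradient inequality bounds the residual between data and fit from one side only. Its integral against $G_0$ vanishes, so the residual is small from both sides on bounded directions $Ah$. Using convexity to reach directions dominated by $G_0$ goes back at least to van de Geer (1997). This handles $L_n$. Testing the same inequality against the estimation error shows that the component of the error in $W_n$ is governed by $\dim W_n$, although the total error involves up to $C\log n$ dimensions.

## 6 Discussion

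Analyticity and positive information do not guarantee efficiency of the Kiefer–Wolfowitz estimator. Under a lower mass bound for $G_0$, they guarantee it for almost all sample sizes. The counterexample places many singular values of the score operator near $n^{-1/2}$, which cannot happen at most scales.

The results have three limitations. First, the likelihood is maximized over distributions on a fixed compact interval, also in Theorem 4.1. Second, (A1) excludes unbounded likelihood ratios, such as those of Gaussian mixtures and uncensored durations. Third, we do not treat finitely supported $G_0$, for which the nuisance directions generally form a cone rather than a linear space.

## A Proofs for Section 2

*Proof of Lemma 2.1.* A function holomorphic and bounded near $Z$ has geometrically decreasing Chebyshev coefficients. By Cauchy's estimates, this applies to $k_{\theta,z}(x)$ and its $\theta$-derivatives, uniformly in $\theta$ and $x$. This proves part 1.

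Consequently $f_{\theta,G}$ and its gradient are determined up to $C\epsilon$ by specifying $\theta$ and the first $C\log(1/\epsilon)$ moments $\int T_j\,dG$ to accuracy $\epsilon$. This proves part 2, as in Ghosal and van der Vaart (2001).

If $g\perp\mathcal T$, the analytic function $z\mapsto\langle k_z,g\rangle$ vanishes on the infinite support of $G_0$, and hence on $Z$. Its Chebyshev coefficients vanish too, which proves part 3. For part 4, differentiate the likelihood along $(1-t)G+t\delta_z$ at $t=0$. ∎

*Proof of Lemma 2.2.* Take an $N^{-3}$-net with at most $\exp(C\log^2N)$ elements. Bernstein's inequality gives
$$\sqrt n\,|\mathbb G_n(g1_B)|\le\sqrt{2nx}\,\|g1_B\|+x\|g1_B\|_\infty$$
with probability at least $1-2e^{-x}$. Use $x=2C\log^2N$ and a union bound over the net. With probability at least $1-1/N$ we have $n\mathbb P_n(B)\le N^2$. On that event, passing from the net to $\mathcal F$ costs at most $C/N$. ∎

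## B Proofs for Section 3

*Proof of Theorem 3.3. Step 1 – The model.* Let $Z=[-1,1]$, $\Theta=[-1/4,1/4]$ and $\theta_0=0$. Under $P$, a countably valued covariate $V$ and a uniform sign $Y$ are independent, with $P(V=0)\ge1/2$. Set
$$k_{\theta,z}(v,y)=1+y(\theta+b_v(z)),\qquad b_0=0.$$
The remaining $b_v$ will be linearly independent real polynomials with $\int b_v\,dG_0=0$ and $|b_v|\le1/4$ on the complex disc $|z|\le2$. Together with the constant $1$, they will span all polynomials.

These properties give (A1) and identifiability. Since $y1_{v=0}\perp\mathcal T$ and $s_0=y$, we also have $\tilde I\ge1/2$. The mean of $Y$ over the observations with $V=0$ is $\sqrt n$-consistent.

We add covariate values in stages. Put $n_0=1$ and $p_l=2^{-l-2}n_{l-1}^{-2}$. Stage $l$ first adds one value of probability $p_l$. Its polynomial is a small multiple of the centered monomial of least positive degree that is not yet in the span. Let $\mathcal V'$ be the set of nonzero values constructed so far, and choose an integer $K\ge1$ such that, for all coefficients $t_v$,
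$$\sum_{v\in\mathcal V'}|t_v|\le K\Big\|\sum_{v\in\mathcal V'}t_vb_v\Big\|_{L^1(G_0)}.\tag{B.1}$$

Next add $m$ values, labelled $i=1,\dots,m$, each of probability $p_l/m$. Define
$$N=200l^2Km,\qquad n=n_l=\lceil e^{16N}\rceil,\qquad\alpha=\sqrt{p_lm/n},\qquad\epsilon=lKm\alpha/p_l.$$
With the odd integers $N_i=N+2i+1$, let
$$B_i(z)=\left(\frac{T_{N_i}((z-i/m)/2)}{N_i(z-i/m)/2}\right)^2,\qquad b_i=\epsilon\Big(B_i-\int B_i\,dG_0\Big).$$
For odd $j$ we have $|T_j(t)|\le\min(1,j|t|)$ on $[-1,1]$ and $|T_j'(0)|=j$. Hence, on $Z$,
$$B_i(i/m)=1,\qquad0\le B_i(z)\le\min\Big(1,\frac4{N^2(z-i/m)^2}\Big),\qquad\int B_i\,dG_0\le\frac4N.\tag{B.2}$$
The $B_i$ have distinct degrees between $2N$ and $4N$. Bernstein's growth bound for polynomials gives $|B_i|\le(2+\sqrt5)^{4N}\le e^{6N}$ on $|z|\le2$.

Note that $\alpha\ge c_l\sqrt{\log n/n}$ with $c_l>0$ independent of $m$. Choose $m$ so large that the new degrees exceed all earlier ones and
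$$m>|\mathcal V'|,\quad p_lm\ge l,\quad np_l/m\ge l,\quad n>n_{l-1},\quad\epsilon\le e^{-7N},\quad l\zeta_n\le c_l.$$
All required properties of the $b_v$ now hold. The probability left over after all stages is assigned to $V=0$. It suffices to show that $|\hat\theta_n|\ge\alpha/20$ with probability tending to one as $l\to\infty$.

*Step 2 – Optimality conditions.* With probability at least $1-1/n$, no value from a later stage is observed. We work on this event and may assume that $\hat\theta_n$ is interior. Put
$$\eta_v=\hat\theta_n+\int b_v\,d\hat G_n,\quad\hat p_v=\mathbb P_n(V=v),\quad S_v=\mathbb P_n(Y1_{V=v}),\quad r_v=\frac{S_v-\hat p_v\eta_v}{1-\eta_v^2}.$$
The score equation is $\sum_vr_v=0$. Since $|\eta_v|\le1/2$, the gradient inequality gives
$$F(z):=\sum_vr_vb_v(z)\le\sum_vr_v\eta_v\le\Delta:=\frac13\sum_{v:\,\hat p_v>0}\frac{S_v^2}{\hat p_v}.$$
At most $2m$ values contribute, and each ratio has expectation at most $1/n$. Thus $\Delta=O_P(m/n)$. As $\int F\,dG_0=0$, we also have $\|F\|_{L^1(G_0)}\le2\Delta$.

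Let $\Sigma=\sum_{i\le m}|r_i|$ and $\Sigma'=\sum_{v\in\mathcal V'}|r_v|$. By (B.1) and (B.2),
$$\Sigma'\le K(2\Delta+8\epsilon\Sigma/N).$$
Evaluating $F\le\Delta$ at $i/m$ yields
$$(r_i)_+\le\frac{\Delta+\Sigma'}\epsilon+\frac{4\Sigma}N+\sum_{j\ne i}|r_j|B_j(i/m).$$
By (B.2), $\sum_{i\ne j}B_j(i/m)\le14m^2/N^2$ for each $j$. Summing over $i$ therefore gives $\sum_i(r_i)_+\le3Km\Delta/\epsilon+\Sigma/4$. The score equation now implies
$$r_0\ge\Sigma-2\sum_i(r_i)_+-\Sigma'\ge\frac\Sigma4-\frac{8Km\Delta}\epsilon=\frac\Sigma4-O_P(\alpha/l).\tag{B.3}$$

*Step 3 – The bias.* Since $B_i\ge0$, we have $\eta_i\ge-|\hat\theta_n|-4\epsilon/N$. Also $\sum_i\hat p_i=O_P(p_l)$ and $p_l\epsilon/N=\alpha/(200l)$. Therefore
$$\Sigma\ge\sum_i(S_i)_--|\hat\theta_n|-O_P(\alpha/l).$$
The central limit theorem and uniform integrability give $\mathbb E\sum_i(S_i)_-\sim\alpha/\sqrt{2\pi}$. By the Efron–Stein inequality, the variance of this sum is at most $Cp_l/n=o(\alpha^2)$.

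Finally, $|r_0|\le\frac43(|S_0|+|\hat\theta_n|)$ and $S_0=O_P(n^{-1/2})=o_P(\alpha)$. Inserting these bounds in (B.3) gives
$$\frac{19}{12}\,|\hat\theta_n|\ge\Big(\frac1{4\sqrt{2\pi}}-o_P(1)\Big)\alpha,$$
which proves the claim. ∎

## C Proofs for Section 4

We use two classical facts about polynomials $p$ of degree at most $N$ on a fixed compact interval $I$. The sum of the absolute coefficients of $p$ is at most $C^{N+1}\sup_I|p|$. Remez's inequality states that $\sup_I|p|\le(4|I|/|E|)^N\sup_E|p|$ for measurable $E\subset I$.

**Lemma C.1.** Let $\nu$ be a finite measure on $I$ with a nonzero absolutely continuous part. For any $t_0,\dots,t_N$ there is $h$ with $\int z^jh\,d\nu=t_j$ for $j\le N$ and $\|h\|_\infty\le C^{N+1}\max_j|t_j|$.

*Proof.* The measure $\nu$ dominates a multiple of Lebesgue measure on a set $E$ of positive length. On at least half of $E$ we have $|p|\le C\|p\|_{L^1(\nu)}$. By the two facts above, the functional $z^j\mapsto t_j$ has norm at most $C^{N+1}\max_j|t_j|$ with respect to $L^1(\nu)$. Extend it by the Hahn–Banach theorem. ∎

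*Proof of Theorem 4.1. Step 1 – Change of time.* Use the time scale $u=\int_0^t\exp(\theta_0^\top b(t',V))\,dt'$. Let $U$, $\bar U\le u^*$ and $\tilde b(u,V)$ denote $Y$, $\bar Y$ and $b$ on this scale. Put
$$S(u)=\int e^{-zu}\,dG_0(z),\qquad\alpha=-S'/S,\qquad\varrho(u)=P(\bar U>u).$$
For $g$ Lipschitz in $u$, possibly depending on $V$, define $\phi_g=g'/S'-g/S$. Since $(g/S)'=-\alpha\phi_g$,
$$\mathcal Bg:=\delta\,\frac{g'(U)}{S'(U)}+(1-\delta)\frac{g(U)}{S(U)}=g(0)+\delta\phi_g(U)-\int_0^U\phi_g\,\alpha\,du.$$
If $g(0)$ is deterministic, the isometry for counting process integrals gives
$$\|\mathcal Bg\|^2=g(0)^2+\mathbb E\int_0^{\bar U}\phi_g^2\,|S'|\,du.\tag{C.1}$$
If $g$ depends on $u$ alone, then $\|\mathcal Bg\|^2$ is comparable to $g(0)^2+\int g'^2\varrho\,du$. The lower bound follows from (C.1) and the term with $\delta=1$. For the upper bound, use $g(U)^2\le2g(0)^2+2u^*\int_0^Ug'^2$.

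Direct differentiation gives $k_z=\mathcal B(e^{-zu})$ and $\dot k_z=\mathcal Bg_z$, where $g_z=-ze^{-zu}\int_0^u\tilde b$. Define
$$\bar\phi_z(u)=\mathbb E[\phi_{g_z}(u,V)\mid\bar U>u],\qquad\bar g_z(u)=-S(u)\int_0^u\alpha\bar\phi_z,$$
with $\bar\phi_z=0$ where $\varrho=0$. Then $\phi_{\bar g_z}=\bar\phi_z$. By (C.1), $\dot k_z-\mathcal B\bar g_z$ is orthogonal to $\mathcal Bg$ for every $g=g(u)$, and hence to $\mathcal T$.

*Step 2 – Approximation of the projected score.* Let $\psi$ be a component of $\bar g_z'$, and extend $\psi$ and $\varrho$ by zero outside $[0,u^*]$. Uniformly in $z$, the function $\psi$ is bounded and $\varrho\psi$ has bounded variation, because $\varrho\bar\phi_z=\mathbb E[\phi_{g_z}1_{\bar U>u}]$. The identity
$$\varrho(u)\big(\psi(u)-\psi(u-t)\big)=(\varrho\psi)(u)-(\varrho\psi)(u-t)+\big(\varrho(u-t)-\varrho(u)\big)\psi(u-t)$$
then gives $\int\varrho(u)|\psi(u)-\psi(u-t)|^2du\le C|t|$.

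Convolve $\psi$ with the probability density proportional to $(\sin(Jt)/t)^4$. By Jensen's inequality, the squared error in $L^2(\varrho\,du)$ is at most $C/J$. The convolution is entire and bounded by $Ce^{4J|\operatorname{Im}u|}$. Its Taylor polynomial of degree $CJ$ is therefore within $2^{-J}$ of it on $[0,u^*]$. Writing $\mathcal P_J$ for the polynomials of degree at most $J$, we obtain
$$\sup_z\operatorname{dist}(\mathcal B\bar g_z,\mathcal B\mathcal P_J)\le CJ^{-1/2}.\tag{C.2}$$

*Step 3 – The window.* Let $g=\sum_jg_ju^j\in\mathcal P_J$ satisfy $\|\mathcal Bg\|=1$. Since $\varrho\ge1/2$ on an interval $[0,u_0]$, we have $|g_j|\le C^J$. For $N\ge J$, Lemma C.1 provides $h$ with $\int z^jh\,dG_0=(-1)^jj!\,g_j$ for $j\le N$. Expanding $e^{-zu}$ yields
$$\|h\|_\infty\le C^NJ!,\qquad\|\mathcal Bg-Ah\|\le C^NJ!/N!.$$
Letting $N\to\infty$ shows $\mathcal B\mathcal P_J\subset\mathcal T$. By (C.2), $\Pi_{\mathcal T}\dot k_z=\mathcal B\bar g_z$.

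For $N=2J$ the two bounds are at most $C_1^JJ!$ and $C_1^J/J!$. Enlarging $C_1$, Taylor's formula also gives $\operatorname{dist}(k_z,\mathcal B\mathcal P_J)\le C_1^J/J!$. Let $J_-$ be the largest $J$ with $C_1^JJ!\le\sqrt n\log^{-5}n$. Let $J_+$ be the smallest $J\ge J_-$ with $C_1^J/J!\le n^{-1/2}\log^{-4}n$.

By Stirling's formula, both $J_-$ and $J_+$ are asymptotic to $\log n/(2\log\log n)$. Hence $L_n=\mathcal B\mathcal P_{J_-}$ and $M_n=\mathcal B\mathcal P_{J_+}$ form a window, with
$$\varepsilon_n\le CJ_-^{-1/2}\big(\sqrt{J_+-J_-}+\log\log n\big)\longrightarrow0.$$
Corollary 5.3 proves part 1.

*Step 4 – Piecewise constant hazards.* The law of the data determines the conditional survival function on $[0,t^*]$. Its derivative at zero is $-e^{\gamma^\top V}\int z\,dG$, which identifies $\gamma$. Its values on $I_1$ then identify the Laplace transform of $G$, and the later values identify the baseline hazard.

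Suppose $c^\top\tilde s=0$. We have $s_0=\mathcal Bg$ with $g=S'\int_0^u\tilde b$, so $\alpha\phi_g=(\alpha\int_0^u\tilde b)'$. By (C.1), $c^\top\phi_g$ depends only on $u$ on the set $\{u<\bar U\}$. The same then holds for $c^\top\tilde b$.

For small $u$, this forces the $V$-component of $c$ to vanish. If $c\ne0$, the first $u$ at which $c^\top\tilde b$ is nonzero is a positive constant times $e^{\gamma_0^\top V}$. This variable is not almost surely constant, a contradiction. Thus $\tilde I$ is invertible. ∎

*Proof of Theorem 4.2. Step 1 – Condition (A2).* Given $V$ and $Y_1+Y_2=1$, the odds of $Y_1=1$ are $e^{\theta^\top(V_1-V_2)}$. This identifies $\theta$. The probabilities $P(Y_1=0\mid V)$ then determine the Stieltjes transform of $G$ on an infinite compact set, and so identify $G$.

Elements of $\mathcal T$ are measurable with respect to $\mathcal A=\sigma(V,Y_1+Y_2,Y_3,\dots,Y_K)$. Moreover,
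$$s_0-\mathbb E[s_0\mid\mathcal A]=(V_1-V_2)(Y_1-\mathbb E[Y_1\mid\mathcal A])$$
has invertible covariance. Thus (A2) holds, and Theorem 3.2 gives part 1. For part 2 we use the spectral window from the proof of that theorem.

*Step 2 – Coordinates.* For fixed $q$, a function $F(Y,q)$ is determined by the moments
$$F_S(q)=\mathbb E\Big[F\prod_{t\in S}\frac{1-Y_t}{q_t}\,\Big|\,q\Big],\qquad S\subset\{1,\dots,K\},$$
through an invertible matrix that depends smoothly on $q$. For $c\in\mathbb R$ and $g\in C^K(I)$, define $F=\mathcal B(c,g)$ by $F_\emptyset=c$ and $F_S=(-1)^{|S|-1}g[q_S]$. Here $g[q_S]$ is the divided difference of $g$ at the points $q_t$, $t\in S$. For a signed measure $\mu$ on $Z$,
$$\int k_z\,d\mu=\mathcal B(\mu(Z),g_\mu),\qquad g_\mu(x)=\int\frac{d\mu(z)}{x+z}.$$

*Step 3 – Dimension of the window.* We adapt the displacement argument of Beckermann and Townsend (2017). Let $z_0$ be the midpoint of $Z$ and $p(z)=(z-z_0)^r$. Then $|p|\le(\rho_1z_0)^r$ on $Z$, for some $\rho_1<1$.

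If $\mu=hG_0$ annihilates the polynomials of degree at most $r$, then $\mu(Z)=0$ and $g_\mu(x)=g_{p\mu}(x)/p(-x)$. The derivatives of $1/p(-x)$ up to order $K$ are bounded on $I$ by $Cz_0^{-r}$. Leibniz's rule for divided differences therefore gives $\|Ah\|\le Cz_0^{-r}\|A(ph)\|$.

Impose in addition that $ph\perp\varphi_1,\dots,\varphi_{j-1}$. The min–max principle yields $\sigma_{j+r+1}\le C\rho_1^r\sigma_j$. Hence $\dim W_n\le C\log\log n$.

*Step 4 – Approximation of smooth functions.* Let $\Gamma=|c|+\|g\|_{C^K}$ and $J>K$. By Jackson's theorem, a $C^K$ function has a polynomial approximation of degree less than $J$ whose $C^{K-1}$ error is at most $C/J$ times its $C^K$ norm. Apply this to $(x+z_0)^2g(x)-c(x+z_0)$ in the variable $1/(x+z_0)$. It follows that $g$ is within $C\Gamma/J$, in $C^{K-1}$, of
$$\sum_{j=0}^Jm_j(x+z_0)^{-j-1},\qquad m_0=c,\quad|m_j|\le C^J\Gamma.$$

Rescaling Lemma C.1 gives a measure $\mu$ with bounded density on $[z_0-\eta_0,z_0+\eta_0]$. Its moments $\int(z_0-z)^jd\mu$ equal $m_j$ for $j\le J$ and vanish for $J<j\le2J$. Its total variation is at most $C^J\eta_0^{-J}\Gamma$, with $C$ independent of $\eta_0$.

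The remaining terms in the geometric expansion of $g_\mu$ have $C^{K-1}$ norm at most $C^J\eta_0^J\Gamma$. Fix $\eta_0$ small. We obtain $h=d\mu/dG_0$ with
$$\|h\|_\infty\le C^J\Gamma,\qquad\|\mathcal B(c,g)-Ah\|\le C\Gamma/J.\tag{C.3}$$
In particular, $\mathcal T$ is the closure of the range of $\mathcal B$.

*Step 5 – Regularity of the projection.* We use a variational translation argument in the manner of Savaré (1998). Let $\bar s$ be a component of $\mathbb E[\dot k_z\mid Y,q]$. Since $\dot k_z$ is linear in $V$ for given $(Y,q)$, the function $\bar s$ is Lipschitz in $q$, uniformly in $z$. Put
$$\mathcal J(c,g)=\|\mathcal B(c,g)-\bar s\|^2=\inf\mathcal J+\|\mathcal B(c,g)-\Pi_{\mathcal T}\bar s\|^2.$$
This is an integral over $I^K$ of the squared norm of an affine function of $c$ and the $g[q_S]$, with Lipschitz coefficients.

Given $\eta\in(0,1/2)$, choose $(c,g)$ with $\mathcal J(c,g)\le\inf\mathcal J+\eta$. Then $c$ and the $L^2$ norms of all $g[q_S]$ are bounded by a constant. For $a\in I$ let $g^a(x)=g((1-\eta)x+\eta a)$. The corresponding substitution shrinks the domain of integration, and changes the coefficients and the Jacobian by $O(\eta)$. Hence $\mathcal J(c,g^a)\le\inf\mathcal J+C\eta$.

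Average $g^a$ against a fixed smooth probability density with compact support inside $I$. By convexity, the average $g_\eta$ satisfies
$$\|\mathcal B(c,g_\eta)-\Pi_{\mathcal T}\bar s\|\le C\sqrt\eta,\qquad\|g_\eta\|_{C^K}\le C\eta^{-K-1}.$$
Applying (C.3) with $J=\lceil\eta^{-K-2}\rceil$ gives $\omega(r)\le C(\log r)^{-1/(2K+4)}$.

For the spectral window, $\beta_n\le\omega(n^{1/4})+n^{-1/4}\log^bn$. Together with Step 3, this shows $\varepsilon_n\to0$. ∎

## D Proofs for Section 5

*Proof of Theorem 5.2.* Write $(\theta,G)$ for $(\tilde\theta_n,\tilde G_n)$, and drop the index $n$ from subspaces. Inequalities with a constant $C$ hold with probability tending to one. Put
$$f=f_{\theta,G},\quad v=f-1,\quad w=\sqrt n(f_{\theta_0,G}-1),\quad e=\sqrt n\,v-w,\quad s=\int\dot k_z\,dG.$$
The moment differences $c_j=\int T_j\,d(G-G_0)$ satisfy $|c_j|\le2$. We have $w=\sqrt n\sum_jc_ja_j\in\mathcal T$ and $s-s_0=\sum_jc_j\dot a_j$. Define the residual
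$$R(g)=\sqrt n\big(\mathbb P_ng-P(fg)\big)=\mathbb G_ng-\langle w+e,g\rangle.$$

*Step 1 – A priori bounds.* By (A1), $P\log f\le-c\|v\|^2$ and $\|\log f\|\le C\|v\|$. Lemma 2.2 with $N=n$ gives
$$-\log n\le\ell_n(\theta,G)\le C\big(\sqrt n\,\|v\|\log n+\log^2n\big)-cn\|v\|^2.$$
Thus $\sqrt n\|v\|\le C\log n$. Compactness and identifiability imply $(\theta,G)\to(\theta_0,G_0)$ in probability, with the weak topology for $G$. Each $c_j$ therefore tends to zero in probability, and
$$\|v\|_\infty+\|s-s_0\|_\infty=o_P(1),\qquad\|e-\tau^\top s_0\|_\infty=o_P(|\tau|).$$
Since $w\perp\tilde s$, we get $\sqrt n\langle v,\tilde s\rangle=\tilde I\tau+o_P(|\tau|)$. Consequently,
$$|\tau|+\|w\|\le C\log n,\qquad R(\tilde s)=\mathbb G_n\tilde s-\tilde I\tau+o_P(|\tau|).\tag{D.1}$$
For $g$ in a tame class, possibly multiplied by a deterministic indicator, Lemma 2.2 now yields
$$|R(g)|\le C\big(\|g\|\log n+n^{-1/2}\|g\|_\infty\log^2n+n^{-3/2}\big).\tag{D.2}$$

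*Step 2 – Linearized optimality.* The gradient inequality states that $R(k_{\theta,z}/f)\le0$. The differences $k_z-k_{\theta,z}/f$ lie in a tame class and have norm at most $Cn^{-1/2}\log n$. By (D.2), $\sup_zR(k_z)\le Cn^{-1/2}\log^2n$. Since $\int R(k_z)\,dG_0=R(1)=0$, it follows for all bounded $h$ that
$$|R(Ah)|\le\|h\|_\infty\int|R(k_z)|\,dG_0\le C\|h\|_\infty\,n^{-1/2}\log^2n.\tag{D.3}$$
The same comparison, together with $P\nabla_\theta f=0$, gives
$$n^{-1/2}\nabla_\theta\ell_n(\theta,G)=R(\nabla_\theta f/f)=R(s)+o_P(1).\tag{D.4}$$

*Step 3 – Directions outside the window.* Take an orthonormal basis $(g_i)$ of $L$ and corresponding $h_i$ from (W1). By (D.3),
$$|R(g_i)|\le C\log^{-2}n+|\mathbb G_n(g_i-Ah_i)|.$$
The last term has second moment at most $\log^{-8}n$. Summing squares over the basis gives
$$\sup_{g\in L,\ \|g\|\le1}|R(g)|=O_P(\log^{-3/2}n).\tag{D.5}$$

By (W2), $\|w-\Pi_Mw\|\le2\log^{-4}n$. The integral formula for Chebyshev coefficients gives $\|a_j-\Pi_Ma_j\|\le\min(2n^{-1/2}\log^{-4}n,\,C\rho^j)$. Therefore
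$$|\mathbb G_n(w-\Pi_Mw)|\le2\sqrt n\sum_j|\mathbb G_n(a_j-\Pi_Ma_j)|=O_P(\log^{-3}n).\tag{D.6}$$

*Step 4 – Reduction to the window.* Let $r$ be either $s-s_0$ or $\Pi_{\mathcal T}s_0$, and put $r'=r-\Pi_Lr$. In both cases $\|r'\|$ and $\mathbb G_nr'$ are $o_P(1)$. For the deterministic function $\Pi_{\mathcal T}s_0$, this follows from (W3). For $s-s_0$, write $\mathbb G_nr'=\sum_jc_j\mathbb G_n(\dot a_j-\Pi_L\dot a_j)$, where the second factors have mean absolute value at most $C\rho^j$.

The decomposition
$$R(r)=R(\Pi_Lr)+\mathbb G_nr'-\langle e,r'\rangle-\langle w-\Pi_Mw,r\rangle-\langle\Pi_Ww,r\rangle$$
now gives
$$|R(r)|\le o_P(1+|\tau|)+2\beta_n\|\Pi_Ww\|.\tag{D.7}$$
We have $s=\tilde s+\Pi_{\mathcal T}s_0+(s-s_0)$ and $\beta_n\to0$. By (D.1), (D.4) and (D.7), it remains to prove that
$$\|\Pi_Ww\|=O_P(D_n+|\tau|).\tag{D.8}$$

*Step 5 – Testing optimality against the error.* Let $y=f-f_{\theta,G_0}$ and $g=yv/f$, so that $y/f=y-g$. Integrating the gradient inequality against $G_0$ gives $R(y/f)\ge0$.

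The function $y-n^{-1/2}(w+\tau^\top(s-s_0))$ lies in a tame class. By Taylor's formula, it is bounded by $Cn^{-1}\log^2n$. Applying (D.2) to it, we obtain
$$0\le R(w)+\tau^\top R(s-s_0)-\sqrt n\,R(g)+o_P(1).\tag{D.9}$$

To bound $R(g)$, let $(u_i)$ be an orthonormal basis of $\operatorname{span}\{a_j:j\le J\}$. Here $J\le C\log n$ is chosen so that $\sum_{j>J}\|a_j\|_\infty\le n^{-2}$. Define the deterministic set
$$B=\Big\{x:\sum_iu_i(x)^2>n\log^{-10}n\Big\}.$$
Include in $B$ the null set on which the basis expansions of $a_0,\dots,a_J$ fail. For large $n$, we have $nP(B)\le(J+1)\log^{10}n\le\log^{12}n$.

Both $v$ and $y$ are uniformly within $Cn^{-1/2}\log n$ of $n^{-1/2}w$. Outside $B$, Cauchy–Schwarz and (D.1) therefore give $|v|+|y|\le C\log^{-4}n$. It follows that $\|g1_{B^c}\|\le Cn^{-1/2}\log^{-3}n$ and $\|g1_{B^c}\|_\infty\le C\log^{-8}n$. By (D.2), $\sqrt nR(g1_{B^c})=o_P(1)$.

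On $B$, we have
$$\sqrt n\,\|v1_B\|\le\|w1_B\|+1,\qquad\sqrt n\,\|g1_B\|\le o_P(1)(\|w1_B\|+1),$$
where the second bound uses $\|v\|_\infty=o_P(1)$. Lemma 2.2 with $N=\log^{12}n$ then yields
$$\sqrt n\,|R(g)|\le CD_n(\|w1_B\|+D_n)+o_P(1)(1+\|w1_B\|^2).\tag{D.10}$$

*Step 6 – The error inside the window.* Let $S_B=\operatorname{span}\{a_j1_B:j\le C\log\log n\}$. For $C$ large, geometric decay and the bound on $P(B)$ give $\operatorname{dist}(w1_B,S_B)\le\log^{-2}n$. Put
$$L'=L\cap S_B^\perp,\qquad\bar w=w-\Pi_{L'}w.$$
Then $\|\Pi_Ww\|\le\|\bar w\|$. Moreover,
$$\|w1_B\|^2=\langle w,w1_B\rangle\le\|\bar w\|\,\|w1_B\|+C/\log n,$$
so $\|w1_B\|\le\|\bar w\|+1$.

The orthogonal complement of $L'$ in $M$ is deterministic and has dimension at most $\dim W+C\log\log n$. The operator norm of $\mathbb G_n$ on this space is therefore $O_P(D_n)$. Using (D.1), (D.5) and (D.6),
$$R(w)=R(\Pi_{L'}w)+\mathbb G_n\bar w-\|\bar w\|^2-\langle e,\bar w\rangle\le o_P(1)+O_P(D_n+|\tau|)\|\bar w\|-\|\bar w\|^2.$$
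Insert this bound, (D.7) and (D.10) in (D.9). The result is
$$(1-o_P(1))\|\bar w\|^2\le O_P(D_n+|\tau|)\,\|\bar w\|+O_P(D_n^2+|\tau|^2),$$
which proves (D.8). ∎

*Proof of Corollary 5.3.* The estimator satisfies $\ell_n(\hat\theta_n,\hat G_n)\ge0$, so Theorem 5.2 applies. With probability tending to one, $\hat\theta_n$ is interior and the score vanishes. Solving for $\tau$ gives the expansion.

Now restrict to sample sizes on which $\varepsilon_n\to0$, and fix $K>0$. Taylor's formula gives
$$\sup_{|\tau|\le K}|\ell_n(\theta_0+\tau/\sqrt n,G_0)|=O_P(1).$$
Theorem 5.2 thus applies to every random choice of $|\tau|\le K$ and of a maximizing $G$. Its remainder is therefore $o_P(1)$ uniformly over these choices.

The function $pl_n$ is Lipschitz. On any segment near $\theta_0$, its derivative agrees almost everywhere with that of $\ell_n(\cdot,G)$ at a maximizing $G$, because the latter touches $pl_n$ from below. Integration gives, uniformly in $|\tau|\le K$,
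$$pl_n(\theta_0+\tau/\sqrt n)-pl_n(\theta_0)=\tau^\top\mathbb G_n\tilde s-\tfrac12\tau^\top\tilde I\tau+o_P(1).$$
Substituting the expansion of $\hat\theta_n$ shows that twice the log-likelihood ratio equals $(\mathbb G_n\tilde s)^\top\tilde I^{-1}\mathbb G_n\tilde s+o_P(1)$. This converges in distribution to $\chi^2_d$. ∎
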